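\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\cR{\mathcal R}
\def\cK{\mathcal K}
\def\KL{\mathrm{KL}}
\def\TV{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Minimax risks of Gaussian signal detection for arbitrary alternatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimax risk of testing that a standard Gaussian vector has mean zero against an arbitrary set $\Theta$ of means. Goswami and Mukherjee recently found sharp asymptotics for this risk when $\Theta$ consists of square submatrices. We show that for every $\Theta$, in every dimension and on both sides of the detection boundary, the risk is governed by one quantity: the smallest logarithmic second moment $\chi(\Theta)$ of a mixture likelihood ratio. Above the boundary, we give an integral formula in $\chi$ for a pair of error exponents that some test always attains. The formula is best possible for every convex profile of $\chi$. Together with a new lower bound, it determines the signal strength needed for any small risk within a factor $4/\sqrt7+o(1)<1.52$. Below the boundary, the difference between $1$ and the risk is of order $\sqrt\chi$, up to a universal rescaling of the signal.

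For alternatives with a transitive symmetry, we prove a nonasymptotic form of Chernoff's theorem with a logarithmic error. We also obtain exact exponents for planted hypergraphs, and for subtensors with unrelated side lengths, including two-sided signals in the dense regime. The proofs combine imaginary Gaussian noise, the Wasserstein gradient flow of entropy, and Ehrhard's inequality.
\end{abstract}
\maketitle

\section{Introduction}

The minimax theory of signal detection has been built one alternative at a time. Detection boundaries are known for ellipsoids and sparse vectors \citep{IS,Baraud}, for various families of sets \citep{ABDL}, for many cones \citep{WWG}, and for submatrices and subtensors \citep{BI,LZ,KC}. In each case one designs a test for the problem at hand and matches it with a lower bound, usually through the second moment of a mixture likelihood ratio.

A finer question, going back to \citet{Chernoff}, is how fast the risk approaches $0$ or $1$. \citet{MS} studied it for sparse regression. \citet{GM} answered it for square submatrices and for subtensors with comparable side lengths. They identify two obstacles: the log-likelihood ratio is not a sum of independent terms, and the plain second moment gives weak bounds. They overcome these with truncations adapted to each regime. General side lengths and two-sided signals are among the problems they leave open.

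This paper develops a theory of risks that assumes nothing about the alternative. Its main conclusion is that the plain second moment, viewed as a function of the signal strength, controls the risk from above as well as from below. This holds when the risk is exponentially small and when it is close to $1$. The bounds above the boundary have optimal constants. In particular, one formula yields both the sum-test and the scan-test exponents of \citet{GM}.

\subsection{Model, notation and statement of the testing problem}
We observe $X=\theta+Z$, where $Z$ has independent $N(0,1)$ coordinates and $\theta$ belongs to $\R^D$ or to $\ell^2$. Let $\P_\theta$ be the law of $X$. Given any nonempty set $\Theta$, we test
\[
H_0:\theta=0\qquad\text{against}\qquad H_1:\theta\in\Theta .
\]
A test is a measurable function $T(X)\in[0,1]$. Its two errors and the minimax risk are
\[
\alpha(T)=\E_0T,\qquad \beta(T)=\sup_{\theta\in\Theta}\E_\theta(1-T),\qquad
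\cR(\Theta)=\inf_T\{\alpha(T)+\beta(T)\}.
\]
Throughout, a \emph{prior} is a finitely supported probability measure. For a prior $\pi$, let $\P_\pi=\int\P_\theta\,d\pi$ and $L_\pi=d\P_\pi/d\P_0$. Taking infima over priors on $\Theta$, we define
\begin{equation}\label{eq:chi}
\chi(\Theta)=\inf_\pi\log\E_0L_\pi^2=\inf_\pi\log\iint e^{\ip\theta{\theta'}}d\pi(\theta)\,d\pi(\theta'),
\qquad
\cK(\Theta)=\inf_\pi\KL(\P_\pi\|\P_0).
\end{equation}
Thus $e^{-\chi(\Theta)}$ is the capacity of $\Theta$ for the kernel $e^{\ip\theta{\theta'}}$. We call $\Theta$ \emph{symmetric} if it is an orbit of a finite group of orthogonal maps. In that case both infima are attained at the uniform prior, and $\chi$ is the log-moment generating function of the overlap of two random signals.

\subsection{Summary of main results for arbitrary alternatives}

\noindent\emph{Above the detection boundary.}
Theorem~\ref{thm:upper} shows that for every $x\ge0$ there is a test with $\alpha\le e^{-x}$ and $\beta\le e^{-y}$, where
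\begin{equation}\label{eq:summary}
y=\int_0^1\big(\chi(c\Theta/\sqrt2)-x\big)^+\,\frac{dc}{c^2}.
\end{equation}
Theorem~\ref{thm:lower} is a bound in the opposite direction. Together the two theorems give
\begin{equation}\label{eq:sandwich}
\cR\big(\tfrac4{\sqrt7}\Theta\big)\le e^{-\chi(\Theta)/8}
\qquad\text{and}\qquad
\cR(\Theta)\ge e^{-\chi(\Theta)/8-O(\log(2+\chi(\Theta)))}.
\end{equation}
The constant $1/8$ in the second bound and the constant $4/\sqrt7$ in the first are optimal.

\smallskip
\noindent\emph{Below the detection boundary.}
Theorem~\ref{thm:below} shows that, for an absolute constant $c_*>0$,
\[
\min\Big\{\tfrac12,\sqrt{e^{\chi(c_*\Theta)}-1}\Big\}\le1-\cR(\Theta)\le\tfrac12\sqrt{e^{\chi(\Theta)}-1}.
\]
The upper bound is the classical chi-square inequality. The lower bound says that it can always be reversed.

\subsection{Subtensors and other planted structures}
For symmetric alternatives, Theorem~\ref{thm:chernoff} shows that $-\log\cR$ equals the Chernoff information of the uniform mixture up to a logarithmic term. So the classical large deviation formula survives the loss of independence. Theorem~\ref{thm:template} shows that \eqref{eq:summary} gives the exact trade-off between the two errors for planted hypergraphs of any shape, up to an explicit error term. Corollary~\ref{cor:tensor} treats subtensors with no relation between the side lengths. It also gives the exact dense-regime exponent for two-sided signals, and for signals measured in $\ell_p$ with $p\le2$.

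\subsection{Discussion of proof method}
To pass from a large second moment to a test, we add an independent \emph{imaginary} Gaussian vector to the data. We then evaluate the Laplace transform of the optimal prior at the resulting complex point. Under the null, its squared modulus has mean equal to the second moment. Under an alternative, its log-modulus is subharmonic, so the noise can only increase it on average. This yields $\cK(\Theta)\ge\chi(\Theta/\sqrt2)$.

Relative entropy is an average, and we need exponentially small errors. Here we use that weakening the signal is the Ornstein--Uhlenbeck flow, which is the Wasserstein gradient flow of relative entropy. If the entropy stays large along this flow, then no law can be close in entropy to both hypotheses. Integrating along the flow produces \eqref{eq:summary}.

The lower bounds on the risk rest on the convexity of $\log L_\pi$. By Ehrhard's inequality, $\log L_\pi$ is distributed as a convex function of a single Gaussian variable, which replaces additivity. Below the boundary we amplify a small advantage by superposing many independent signals.

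\subsection{Organization}
Section~\ref{sec:main} states the results and Section~\ref{sec:disc} discusses them. Section~\ref{sec:prelim} proves the two entropy inequalities just described. Sections~\ref{sec:above}--\ref{sec:sym} contain the remaining proofs.

\subsection{Notation}
We write $\gamma$ for the standard Gaussian measure, $\Phi$ for the normal distribution function, $|\cdot|$ for the Euclidean norm and $W_2$ for the quadratic Wasserstein distance. The letter $C$ denotes absolute constants. We put $c\Theta=\{c\theta:\theta\in\Theta\}$. For a prior $\pi$, let $c\pi$ be the law of $c\theta$ when $\theta\sim\pi$, and let $K_\pi(c)=\KL(\P_{c\pi}\|\P_0)$. For a nondecreasing function $K$ on $[0,1]$ we set
\begin{equation}\label{eq:Y}
Y_K(x)=\int_0^1(K(c)-x)^+\,\frac{dc}{c^2},\qquad x\ge0 .
\end{equation}

\section{Main Results}\label{sec:main}

\subsection{Results for arbitrary alternatives}
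In this subsection $\Theta$ is any nonempty subset of $\R^D$ or $\ell^2$.

\subsubsection{Above-boundary regime}

\begin{theorem}[Attainable exponents]\label{thm:upper}
Let $K(c)=\cK(c\Theta)$ or $K(c)=\chi(c\Theta/\sqrt2)$. Let $x\ge0$, and let
\[
y=Y_K(x)\qquad\text{or}\qquad y=\frac{1-s}s\big(K(\sqrt s)-x\big)\ \text{ for some }s\in(0,1).
\]
Then there is a test $T$ with $e^x\alpha(T)+e^y\beta(T)\le1$.
\end{theorem}

\begin{theorem}[Unattainable exponents]\label{thm:lower}
If a test has errors $\alpha,\beta\le1/2$, then
\[
\big(\Phi^{-1}(1-\alpha)+\Phi^{-1}(1-\beta)\big)^2\le\min\Big\{\chi(\Theta)+\log2,\ \frac{2\cK(\Theta)}{1-\beta}\Big\}.
\]
\end{theorem}

To express these bounds in terms of signal strength, let $A^*(\varepsilon)=\inf\{A>0:\cR(A\Theta)\le\varepsilon\}$. Let $A_\chi(t)=\inf\{A>0:\chi(A\Theta)\ge t\}$, and define $A_\cK(t)$ in the same way.

\begin{corollary}[The minimax risk]\label{cor:risk}
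\leavevmode
\begin{enumerate}
\item For every $s\in(0,1)$,
\begin{equation}\label{eq:risk}
\Phi\Big(-\tfrac12\sqrt{\chi(\Theta)+\log2}\Big)\le\cR(\Theta)\le e^{-(1-s)\cK(\sqrt s\,\Theta)}\le e^{-(1-s)\chi(\sqrt{s/2}\,\Theta)}.
\end{equation}
\item With $t=\log(1/\varepsilon)$,
\[
(1-o(1))A_\chi(8t)\le A^*(\varepsilon)\le\tfrac4{\sqrt7}A_\chi(8t),\qquad
(1-o(1))A_\cK(4t)\le A^*(\varepsilon)\le\tfrac2{\sqrt3}A_\cK(4t),
\]
where $o(1)$ depends only on $\varepsilon$ and vanishes as $\varepsilon\to0$.
\item Along any sequence of alternatives with $4\chi(\Theta/2)\sim\chi(\Theta)\to\infty$, we have $\log\cR(\Theta)\sim-\chi(\Theta)/8$.
\end{enumerate}
\end{corollary}

In particular, consistent detection of $\Theta$ requires $\chi(\Theta)\to\infty$. Conversely, $\chi(\Theta)\to\infty$ implies consistent detection of $b\Theta$ for every fixed $b>\sqrt2$. With $\cK$ in place of $\chi$, any fixed $b>1$ suffices.

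\subsubsection{Below-boundary regime}

\begin{theorem}[Risks close to one]\label{thm:below}
There is an absolute constant $c_*>0$ such that
\[
\min\Big\{\tfrac12,\sqrt{e^{\chi(c_*\Theta)}-1}\Big\}\le1-\cR(\Theta)\le\tfrac12\sqrt{e^{\chi(\Theta)}-1}.
\]
\end{theorem}

\subsection{Results for symmetric alternatives}

\begin{theorem}[Chernoff's theorem for mixtures]\label{thm:chernoff}
Let $\Theta$ be symmetric, let $\pi$ be uniform on $\Theta$, and let $\mathcal C=-\min_{0\le s\le1}\log\E_0L_\pi^s$. Then
\[
\Phi(-\sqrt{2\mathcal C})\le\cR(\Theta)\le e^{-\mathcal C}.
\]
Consequently $0\le-\log\cR(\Theta)-\mathcal C\le\frac12\log(1+\mathcal C)+C$.
\end{theorem}

We now describe a large class for which \eqref{eq:summary} is exact. A \emph{template} has a vertex set $V=V_1\sqcup\dots\sqcup V_d$ with $|V_i|=n_i\ge1$, and a nonempty collection $E$ of nonempty subsets of $V$, called edges. The ambient vertex set is $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_d$ with $|\Omega_i|=N_i\ge n_i$, and $X$ has one coordinate for each subset of $\Omega$. An \emph{embedding} is an injection $\sigma:V\to\Omega$ with $\sigma(V_i)\subset\Omega_i$ for all $i$. The alternative is
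\[
\Theta=\{A\mathbf 1_{\sigma(E)}:\sigma\text{ an embedding}\},\qquad A>0 .
\]
Coordinates that lie in no $\sigma(E)$ are pure noise and may be discarded. Planted graphs correspond to $d=1$. Subtensors correspond to the \emph{complete} template, whose edges are all sets with exactly one vertex in each $V_i$.

For $U\subset V$, let $e(U)$ be the number of edges contained in $U$, and put
\begin{equation}\label{eq:kappa}
\ell(U)=\sum_i|U\cap V_i|\log\frac{N_i}{n_i},\qquad
\kappa(c)=\max_{U\subset V}\Big\{\frac{c^2A^2}2e(U)-\ell(U)\Big\}.
\end{equation}
Let $n=|V|$ and $w=A^2|E|$. Let $\Delta=n$ for the complete template, and $\Delta=n\log n$ otherwise.

\begin{theorem}[Planted hypergraphs]\label{thm:template}
For every template the following hold.
\begin{enumerate}
\item For all $c\ge0$, we have $\kappa(c)-\Delta\le\chi(c\Theta/\sqrt2)\le\kappa(c)+2n$.
\item For all $x\ge0$, every test has $\alpha\ge e^{-x-C(n+\sqrt{nw})}$ or $\beta\ge\Phi\big(-\sqrt{2Y_\kappa(x)}\big)$.
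\item If $x_*$ is the unique solution of $Y_\kappa(x)=x$, then
\[
x_*-\Delta\le-\log\cR(\Theta)\le x_*+C(n+\sqrt{nw}).
\]
\end{enumerate}
\end{theorem}

The error terms are $o(w)$ as soon as $n+\Delta=o(w)$.

\begin{remark}[Optimality]\label{rem:opt}
For symmetric $\Theta$, the profile $c\mapsto\chi(c\Theta/\sqrt2)$ is a convex nondecreasing function of $c^2$ that vanishes at $0$. Any such function can be approximated by multiples of $k(c)=\sum_in_i(c^2-b_i)^+$ with $b_i\ge0$. Take all singletons as edges, put $N_i=n_i\lceil e^{b_iA^2/2}\rceil$, and let $A\to\infty$. The profile is then $A^2k(c)/2+O(1)$, and by part~2 no test improves on both exponents in \eqref{eq:summary} at the scale $A^2$. So \eqref{eq:summary} is optimal for every convex profile.

A one-point alternative shows that $1/8$ is optimal in \eqref{eq:sandwich}. Next take $e^\Lambda$ orthogonal vectors of squared norm $w$, which is the template with one vertex. As $\Lambda\to\infty$ with $w/\Lambda$ fixed, $\chi\sim(w-\Lambda)^+$ and $-\log\cR=((w-2\Lambda)^+)^2/(8w)+o(w)$. The choice $w=7\Lambda/6$ shows that $4/\sqrt7$ is optimal. Letting $w/\Lambda$ decrease to $1$ shows that the factor $\sqrt2$ for consistent detection is optimal.
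\end{remark}

\subsection{Subtensors with general side lengths}
Fix $d\ge1$, and consider $n_1\times\dots\times n_d$ subtensors of an $N_1\times\dots\times N_d$ array. Put
\[
m=\prod_in_i,\qquad D=\prod_iN_i,\qquad n=\sum_in_i,\qquad\Lambda=\sum_in_i\log\frac{N_i}{n_i}.
\]
We consider signals that vanish outside such a subtensor $S$. Let $\Theta^+(A)$ consist of those with $\theta\ge A$ on $S$. Let $\Theta^\pm(A)$ consist of those whose entries on $S$ have absolute value at least $A$. Let $\Theta^{(p)}(A)$ consist of those with $\|\theta\|_p\ge Am^{1/p}$. Finally let $J=J_1\cdots J_d$, where the $J_i$ are independent hypergeometric variables with parameters $(N_i,n_i,n_i)$.

\begin{corollary}[Subtensors]\label{cor:tensor}
\leavevmode
\begin{enumerate}
\item For all side lengths, $\chi(\Theta^+(A))=\log\E e^{A^2J}$ and $\chi(\Theta^\pm(A))=\log\E(\cosh A^2)^J$.
\item With $w=A^2m$,
\[
-\log\cR(\Theta^+(A))=\frac{((w-2\Lambda)^+)^2}{8w}+O(n+\sqrt{nw}).
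\]
\item If $A^2m/\min_in_i\to0$ and $A^2m^2/D\to\infty$, then $\log\cR(\Theta^+(A))\sim-A^2m^2/(8D)$.
\item If $A^4m/\min_in_i\to0$ and $A^4m^2/D\to\infty$, then for $0<p\le2$,
\[
\log\cR(\Theta^\pm(A))\sim\log\cR(\Theta^{(p)}(A))\sim-\frac{A^4m^2}{16D}.
\]
\end{enumerate}
\end{corollary}

Part~1, combined with Corollary~\ref{cor:risk} and Theorem~\ref{thm:below}, gives the minimax signal strength up to absolute constants for every order, shape and risk level. If $w=2(1+\delta)\Lambda$ with $\delta>0$ fixed and $n=o(\Lambda)$, part~2 gives the exponent $\delta^2\Lambda/(4(1+\delta))$. For equal side lengths, parts~2 and~3 recover the above-boundary rates of \citet{GM}, apart from the line separating their dense and sparse phases.

\section{Discussions and Future Directions}\label{sec:disc}

\subsection{Connections to existing literature}

\subsubsection{The second moment method}
The use of $\chi$ for lower bounds is classical \citep{IS,Baraud,ABDL}. \citet{KC} obtained nonasymptotic rates, up to constants, for matrices of arbitrary shape at a fixed risk level. We know of no earlier characterization of error exponents for arbitrary alternatives. In other settings, capacity is known to determine the probabilities that second moments bound from below. Examples are percolation on trees \citep{Lyons} and hitting probabilities of Markov chains \citep{BPP}. The inequality $\cK(\Theta)\ge\chi(\Theta/\sqrt2)$ is similar in spirit to the bound of \citet{Sam} on norms of noisy Boolean functions.

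\subsubsection{Connections to estimation}
For symmetric $\Theta$, let $q(u)=\E\,|\E[\theta\mid u\theta+Z]|^2$ under the uniform prior. The I-MMSE formula \citep{GSV} gives $K_\pi'(u)=uq(u)$. Theorem~\ref{thm:upper} therefore provides tests with exponents
\[
x=\int_0^cu\,q(u)\,du,\qquad y=\int_c^1(1-u)\,q(u)\,du,\qquad0\le c\le1 .
\]
Any formula for the Bayes estimation error thus gives explicit error exponents. When $q$ has a single jump, we are in the all-or-nothing setting of \citet{NWZ}. In that case the value at $x=0$ has the form found by \citet{Liu} for spiked tensors of large order. The nested maximizers of \eqref{eq:kappa} are the counterpart of the layer decomposition used by \citet{LPRZ} for the recovery of planted subgraphs.

\subsubsection{Origin of the tools}
The space of entire functions used below is that of \citet{Bargmann}. Subharmonicity in it was exploited by \citet{Janson} and \citet{Carlen}. The second choice of $y$ in Theorem~\ref{thm:upper} corresponds to an entropy--transport inequality of \citet{BGL}. Ehrhard's inequality was applied to convex functions of Gaussian vectors by \citet{PV} and \citet{Chen}.

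\subsection{Computational considerations}
For finite $\Theta$, computing $\chi$ is a convex quadratic program. For symmetric $\Theta$ it is a one-dimensional expectation. The tests themselves need not be efficient, and for submatrices they cannot always be so under the planted clique conjecture \citep{MW}.

\subsection{Other models and further directions}
The profile of $\chi$ cannot determine the exact exponent in general. For the two-sided signals of Corollary~\ref{cor:tensor}, $\chi(c\Theta)\sim c^4\chi(\Theta)$ and the exponent is $\chi(\Theta)/8$. The templates of Remark~\ref{rem:opt} can approximate the same profile with exponent $4^{-7/3}\chi(\Theta)$. When the side lengths of a submatrix are proportional to those of the matrix, Theorem~\ref{thm:chernoff} reduces the exact exponent to fractional moments of a bipartite spin glass. The recent work of \citet{BM} and \citet{CHI} should be relevant there. We have not optimized $c_*$, and we do not treat non-Gaussian noise.

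\section{Preliminaries and two entropy inequalities}\label{sec:prelim}

For a prior $\pi$, the ratio $L_\pi$ depends only on the projection of $X$ onto the span of the support of $\pi$. Whenever a prior is fixed, we may therefore work in finite dimension.

\begin{lemma}[Elementary facts]\label{lem:basic}
\leavevmode
\begin{enumerate}
\item For $a,b>0$, we have $\min_T\{a\alpha(T)+b\beta(T)\}=\sup_\pi\E_0\min(a,bL_\pi)$. In particular, $1-\cR(\Theta)=\inf_\pi\TV(\P_\pi,\P_0)$.
\item The double integral in \eqref{eq:chi} is convex in $\pi$. If $\Theta$ is finite, a minimizer $\rho$ satisfies $\int e^{\ip\theta{\theta'}}d\rho(\theta')\ge e^{\chi(\Theta)}$ for all $\theta\in\Theta$.
\item The function $K_\pi(c)$ is convex and nondecreasing in $c^2$, and $0\le K_\pi(c)\le\frac{c^2}2\int|\theta|^2d\pi$.
\item For $0\le c\le1$, we have $\chi(c\Theta)\le c^2\chi(\Theta)$ and $\cK(c\Theta)\le c^2\cK(\Theta)$.
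\end{enumerate}
\end{lemma}

\begin{proof}
Tests form a weak-$*$ compact convex subset of $L^\infty(\P_0)$. So part~1 follows from the minimax theorem and the Neyman--Pearson lemma. The double integral equals $\E_0L_\pi^2$, which is convex, and the inequality in part~2 is the first-order condition at $\rho$.

For part~3, write $K_\pi(c)=\frac{c^2}2\int|\theta|^2d\pi-I(\theta;c\theta+Z)$. The mutual information is concave in $c^2$ \citep{GSV}. A nonnegative convex function that vanishes at $0$ is nondecreasing. Part~4 follows from Jensen's inequality and from part~3.
\end{proof}

We use two known transport inequalities. The first is due to \citet{Tal}:
\begin{equation}\label{eq:T2}
W_2^2(Q,\P_\theta)\le2\,\KL(Q\|\P_\theta).
\end{equation}
For the second, let $\nu_t$ be the law of $e^{-t}X_0+\sqrt{1-e^{-2t}}\,Z$, where $X_0$ is square integrable and independent of $Z$. Let $\KL(Q\|\gamma)<\infty$. Then $t\mapsto W_2^2(\nu_t,Q)$ is continuous on $[0,\infty)$ and locally absolutely continuous on $(0,\infty)$, and for almost every $t$,
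\begin{equation}\label{eq:EVI}
\frac12\frac d{dt}W_2^2(\nu_t,Q)+\frac12W_2^2(\nu_t,Q)\le\KL(Q\|\gamma)-\KL(\nu_t\|\gamma).
\end{equation}
This is the evolution variational inequality for the Ornstein--Uhlenbeck flow \citep[Sections~11.1--11.2]{AGS}.

\begin{lemma}[Convex functions of a Gaussian vector]\label{lem:ehr}
If $F:\R^D\to\R$ is convex, then $F(Z)$ has the law of $g(\xi)$, where $\xi\sim N(0,1)$ and $g:\R\to\R$ is convex and nondecreasing.
\end{lemma}

\begin{proof}
Let $g(z)=\min\{t:\gamma(F\le t)\ge\Phi(z)\}$, so that $g(\xi)$ has the right law. The inequality of \citet{Ehr} states that $\Phi^{-1}\circ\gamma$ is concave under Minkowski combinations of convex sets. The set $\{F\le\lambda g(z)+(1-\lambda)g(z')\}$ contains $\lambda\{F\le g(z)\}+(1-\lambda)\{F\le g(z')\}$. It therefore has measure at least $\Phi(\lambda z+(1-\lambda)z')$, which shows that $g$ is convex.
\end{proof}

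We now prove the two inequalities behind Theorem~\ref{thm:upper}.

\begin{proposition}[Entropy dominates the second moment at half the signal energy]\label{prop:imag}
For every $\Theta$, we have $\cK(\Theta)\ge\chi(\Theta/\sqrt2)$.
\end{proposition}

\begin{proof}
Fix a prior $\pi$ with support $\Theta_0\subset\R^D$, and let $k=\chi(\Theta_0/\sqrt2)\ge\chi(\Theta/\sqrt2)$. Let $\rho$ minimize $\iint e^{\ip\theta{\theta'}/2}d\rho\,d\rho$ among priors on $\Theta_0$. Extend $\ip\cdot\cdot$ bilinearly to $\mathbb C^D$ and put
\[
f(z)=\int e^{\ip{\theta'}z/2}d\rho(\theta'),\qquad G=|f(X+iZ')|^2,
\]
where $Z'\sim\gamma$ is independent of $X$. Under the null,
\[
\E_0G=\iint\exp\Big(\frac{|\theta+\theta'|^2-|\theta-\theta'|^2}8\Big)d\rho\,d\rho=e^k .
\]
Under $\P_\theta$ we have $X+iZ'=\theta+\zeta$, where $\zeta=Z+iZ'$ has the same law as $e^{i\phi}\zeta$ for every real $\phi$. The function $\omega\mapsto\log|f(\theta+\omega\zeta)|$ is subharmonic on $\mathbb C$, and $(\log G)^+$ is integrable. Averaging over $|\omega|=1$ and using Lemma~\ref{lem:basic}(2), we get
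\[
\E_\theta\log G\ge2\log f(\theta)\ge2k\qquad\text{for all }\theta\in\Theta_0 .
\]
The variational formula for relative entropy, applied to the pair $(X,Z')$, now gives $\KL(\P_\pi\|\P_0)\ge\E_\pi\log G-\log\E_0G\ge k$.
\end{proof}

\begin{proposition}[No law is close to both hypotheses]\label{prop:flow}
Let $\pi$ be a prior on $\R^D$, and suppose that $\KL(Q\|\P_0)$ and $\KL(Q\|\P_\pi)$ are finite. There is a prior $\pi'$, carried by the support of $\pi$, such that for all $c_0\in(0,1]$,
\[
\KL(Q\|\P_\pi)\ge\int_{c_0}^1\big(K_{\pi'}(c)-\KL(Q\|\P_0)\big)\frac{dc}{c^2}.
\]
\end{proposition}

\begin{proof}
Let $q=dQ/d\P_\pi$. Put $\pi'(\theta)=\pi(\theta)\E_\theta q$ and $dQ_\theta=q\,d\P_\theta/\E_\theta q$. Then $Q=\int Q_\theta\,d\pi'$. By the chain rule, \eqref{eq:T2} and the convexity of $W_2^2$,
\[
\KL(Q\|\P_\pi)=\KL(\pi'\|\pi)+\int\KL(Q_\theta\|\P_\theta)\,d\pi'\ge\frac12W_2^2(Q,\P_{\pi'}).
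\]
Start the Ornstein--Uhlenbeck flow at $\nu_0=\P_{\pi'}$. Then $\nu_t=\P_{e^{-t}\pi'}$. Multiply \eqref{eq:EVI} by $e^t$, integrate over $[0,t_0]$, and drop the nonnegative term at $t_0$. This gives
\[
\frac12W_2^2(\P_{\pi'},Q)\ge\int_0^{t_0}e^t\big(K_{\pi'}(e^{-t})-\KL(Q\|\P_0)\big)dt .
\]
The substitution $c=e^{-t}$ finishes the proof.
\end{proof}

\section{Proofs in the above-boundary regime}\label{sec:above}

\subsection{Proof of Theorem~\ref{thm:upper}}
By Proposition~\ref{prop:imag}, either choice of $K$ satisfies $K\le K_{\pi'}$ for every prior $\pi'$ on $\Theta$. In particular $y$ is finite. By Lemma~\ref{lem:basic}(1), it suffices to show that every prior $\pi$ satisfies
\[
M:=\E_0\min(e^x,e^yL_\pi)\le1 .
\]
Suppose that $M>1$, and define $Q$ by $dQ/d\P_0=\min(e^x,e^yL_\pi)/M$. Then $dQ/d\P_0\le e^x/M$ and $dQ/d\P_\pi\le e^y/M$. Hence $\KL(Q\|\P_0)<x$ and $\KL(Q\|\P_\pi)\le y-\log M$. Proposition~\ref{prop:flow} gives a prior $\pi'$ on $\Theta$ with
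\begin{equation}\label{eq:contra}
y-\log M\ge\int_{c_0}^1(K_{\pi'}(c)-x)\frac{dc}{c^2}\qquad\text{for all }c_0\in(0,1].
\end{equation}
Since $K_{\pi'}$ is nondecreasing, the supremum of the right side over $c_0$ is $Y_{K_{\pi'}}(x)\ge Y_K(x)$. This is a contradiction for the first choice of $y$.

For the second choice, take $c_0=s$. The measure $\frac s{1-s}c^{-2}dc$ on $[s,1]$ is a probability measure under which $c^2$ has mean $s$. By Lemma~\ref{lem:basic}(3) and Jensen's inequality, the right side of \eqref{eq:contra} is at least $\frac{1-s}s(K_{\pi'}(\sqrt s)-x)\ge y$. This is again a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}
All the laws $\P_\theta$ are equivalent, so $\alpha,\beta>0$. Put $a=\Phi^{-1}(1-\alpha)\ge0$ and $b=\Phi^{-1}(1-\beta)\ge0$, and fix a prior $\pi$. The function $\log L_\pi$ is convex. By Lemma~\ref{lem:ehr}, $L_\pi$ has the law of $e^{g(\xi)}$ under $\P_0$, with $g$ convex and nondecreasing. Let $\nu$ be the probability measure $e^g\,d\gamma$ on $\R$. The Neyman--Pearson lemma gives $\nu(a,\infty)\ge\E_0L_\pi T\ge\Phi(b)$. Define $\mu$ by $\nu(a,\infty)=\Phi(\mu-a)$, so that $\mu\ge a+b$.

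We compare $\nu$ with $N(\mu,1)$. Let $\lambda(z)=e^{\mu z-\mu^2/2}$ and $h=e^g-\lambda$. The integral of $h$ against $\gamma$ vanishes on each of $(-\infty,a)$ and $(a,\infty)$. Since $g-\log\lambda$ is convex, the set $\{h<0\}$ is an interval.

This interval cannot meet $(a,\infty)$ without meeting $(-\infty,a)$. Otherwise $h$ would be nonnegative with integral zero on $(-\infty,a)$, and so would vanish there. Convexity would then force $h\ge0$ everywhere. Hence there is $z_0\ge a$ with $h\le0$ on $(a,z_0)$ and $h\ge0$ on $(z_0,\infty)$. It follows that
\begin{equation}\label{eq:cross}
\int_a^\infty hu\,d\gamma=\int_a^\infty h\,(u-u(z_0))\,d\gamma\ge0
\end{equation}
for every nondecreasing $u$ for which the integral exists.

Taking $u=\lambda$ and using $e^{2g}\ge\lambda^2+2h\lambda$, we obtain
\[
\E_0L_\pi^2\ge\int_a^\infty\lambda^2\,d\gamma=e^{\mu^2}\Phi(2\mu-a)\ge\tfrac12e^{(a+b)^2}.
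\]
Taking $u=\mathbf 1_{(z,\infty)}$ gives $\nu(z,\infty)\ge\Phi(\mu-z)$ for all $z\ge a$. So the monotone coupling of $\gamma$ and $\nu$ moves every point of $[a-\mu,\infty)$ by at least $\mu$. By \eqref{eq:T2},
\[
2\,\KL(\P_\pi\|\P_0)=2\,\KL(\nu\|\gamma)\ge\mu^2\Phi(\mu-a)\ge(a+b)^2(1-\beta).
\]
Taking infima over $\pi$ completes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:risk}}
If $\alpha,\beta\le1/2$, Theorem~\ref{thm:lower} shows that one of the two errors is at least the left side of \eqref{eq:risk}. Otherwise the risk exceeds $1/2$. The upper bounds follow from Theorem~\ref{thm:upper} with $x=y=(1-s)K(\sqrt s)$, and from Proposition~\ref{prop:imag}. This proves part~1. The choice $s=7/8$ gives \eqref{eq:sandwich}.

The upper bounds in part~2 follow from $s=7/8$ and $s=3/4$. For the lower bounds, suppose that $\cR(A\Theta)\le\varepsilon<1/2$, and put $z=\Phi^{-1}(1-\varepsilon)$, so that $z^2\sim2t$. Theorem~\ref{thm:lower} gives $\chi(A\Theta)\ge4z^2-\log2$ and $\cK(A\Theta)\ge2(1-\varepsilon)z^2$. By Lemma~\ref{lem:basic}(4), multiplying $A$ by $1+o(1)$ raises these bounds to $8t$ and $4t$.

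Part~3 is \eqref{eq:risk} with $s=1/2$. \qed

\section{Proof in the below-boundary regime}\label{sec:below}

We prove Theorem~\ref{thm:below}. The upper bound is the Cauchy--Schwarz inequality $2\TV(\P_\pi,\P_0)\le(\E_0L_\pi^2-1)^{1/2}$. For the lower bound we need some notation.

For a real power series $h=\sum_{\mathbf j}h_{\mathbf j}z^{\mathbf j}$ on $\R^D$, put $\|h\|^2=\sum_{\mathbf j}\mathbf j!\,h_{\mathbf j}^2$. This Hilbert space has reproducing kernel $e^{\ip\theta{\theta'}}$. Thus, for any prior $\rho$,
\begin{equation}\label{eq:rk}
\Big(\int h\,d\rho\Big)^2\le\|h\|^2\iint e^{\ip\theta{\theta'}}d\rho\,d\rho .
\end{equation}
The homogeneous parts $h_k$ of $h$ are orthogonal. If $h_k(z)=\ip M{z^{\otimes k}}$ with $M$ a symmetric tensor, then $\|h_k\|^2=k!\,|M|^2$. Consequently $\|h_k^2\|^2\le\binom{2k}k\|h_k\|^4\le4^k\|h_k\|^4$. Replacing each monomial of $h_k$ by the corresponding Hermite polynomial gives a polynomial $H_k$ of degree at most $k$ with
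\begin{equation}\label{eq:herm}
\E H_k(\eta+Z)=h_k(\eta),\qquad\E H_k(Z)^2=\|h_k\|^2 .
\end{equation}

\begin{proposition}\label{prop:small}
There is an absolute constant $c_*>0$ with the following property. Let $\pi$ be a prior with $\varepsilon=\TV(\P_\pi,\P_0)<1/2$, and let $h(0)=0$ and $\|h\|=1$. Then $h(c_*\theta)\le\varepsilon$ for some $\theta$ in the support of $\pi$.
\end{proposition}

\begin{proof}
\noindent{\bf Removing outliers.}
Let $B$ be the set of $\theta$ in the support of $\pi$ with $|h_k(\theta)|>4^k$ for some $k\ge1$. We claim that $\pi(B)\le2\varepsilon$, and we may assume that $B$ is nonempty.

The function $g=\sum_{k\ge1}2^{-k}h_k^2$ is even and has $\|g\|\le1$. It satisfies $g(\theta/2)\ge2$ on $B'=B\cup(-B)$. By \eqref{eq:rk}, $\chi(B'/2)\ge\log4$. So \eqref{eq:risk} with $s=1/2$ gives $\cR(B')\le1/2$.

Let $\rho$ be the symmetrization of $\pi(\cdot\mid B)$ under $\theta\mapsto-\theta$. The set $\mathcal A=\{L_\rho\le1\}$ is convex and centrally symmetric, so
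\[
\P_0(\mathcal A)-\P_{\pi(\cdot\mid B)}(\mathcal A)=\P_0(\mathcal A)-\P_\rho(\mathcal A)=\TV(\P_\rho,\P_0)\ge\tfrac12 .
\]
By the inequality of \citet{And}, $\P_\theta(\mathcal A)\le\P_0(\mathcal A)$ for every $\theta$. Hence $\varepsilon\ge\P_0(\mathcal A)-\P_\pi(\mathcal A)\ge\pi(B)/2$, as claimed. The prior $\pi'=\pi(\cdot\mid B^c)$ therefore satisfies $\TV(\P_{\pi'},\P_0)\le3\varepsilon$, and $|h_k|\le4^k$ on its support.

\medskip
\noindent{\bf Amplification.}
Fix $k\ge1$ and suppose that $\mu_k=\int h_k\,d\pi'$ is nonzero. Let $r$ be an integer with $r|\mu_k|\ge4^k$. Draw $\theta_1,\dots,\theta_r$ independently from $\pi'$. Independently, draw $p$ uniformly from the nodes $p_j=\frac14+\frac j{2k}$, $0\le j\le k$, and then draw independent Bernoulli($p$) variables $b_1,\dots,b_r$. Put
\[
\widetilde X=Z+\sum_ib_i\theta_i .
\]
Convolution contracts total variation. Adding the signals one at a time, we see that the law of $\widetilde X$ is within $3r\varepsilon$ of $\gamma$. We claim that for an absolute constant $C_0\ge2$,
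\begin{equation}\label{eq:anti}
\P\big(|H_k(\widetilde X)|\ge C_0^{-k}r|\mu_k|\big)\ge C_0^{-k}.
\end{equation}
This follows from three observations.

First, let $\Sigma=\sum_ih_k(\theta_i)$. Its summands are independent and bounded by $4^k$, and $\E\Sigma^2\ge r^2\mu_k^2\ge16^k$. Expanding the fourth moment gives $\E\Sigma^4\le64(\E\Sigma^2)^2$. By the Paley--Zygmund inequality, $|\Sigma|\ge r|\mu_k|/2$ with probability at least $1/128$.

Second, condition on the $\theta_i$. By \eqref{eq:herm}, the mean of $H_k(\widetilde X)$ given $p$ is $P(p)=\E_b\,h_k(\sum_ib_i\theta_i)$. This is a polynomial in $p$ of degree at most $k$. Since $h_k(0)=0$, we have $P'(0)=\Sigma$. Lagrange interpolation gives
\[
|\Sigma|\le\sum_{j=0}^k\frac{k(2k)^k}{j!\,(k-j)!}|P(p_j)|\le k(4e)^k\max_j|P(p_j)|,
\]
and $p$ attains this maximum with probability at least $1/(k+1)$.

Third, condition also on $p$. Then $H_k(\widetilde X)$ is a polynomial of degree at most $k$ in independent Gaussian variables and Bernoulli variables with parameter in $[\frac14,\frac34]$. By hypercontractivity, its $L^4$ norm is at most $C^k$ times its $L^2$ norm \citep[Chapters~9--10]{OD}. Its $L^2$ norm is at least $|P(p)|$. By the Paley--Zygmund inequality, $|H_k(\widetilde X)|\ge|P(p)|/2$ with probability at least $C^{-k}$, for a larger $C$. This proves \eqref{eq:anti}.

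\medskip
\noindent{\bf Conclusion.}
Let $C_1=2C_0^2$ and take $r=\lceil C_1^k/|\mu_k|\rceil$. Since $|\mu_k|\le4^k\le C_1^k$, we have $r\le2C_1^k/|\mu_k|$. The threshold in \eqref{eq:anti} is at least $(2C_0)^k$. By \eqref{eq:herm} and Chebyshev's inequality, $|H_k(Z)|$ reaches it with probability at most $C_0^{-k}/2$. Therefore $3r\varepsilon\ge C_0^{-k}/2$, which gives $|\mu_k|\le12(C_0C_1)^k\varepsilon$. With $c_*=1/(13C_0C_1)$,
\[
\int h(c_*\theta)\,d\pi'(\theta)=\sum_{k\ge1}c_*^k\mu_k\le12\varepsilon\sum_{k\ge1}13^{-k}=\varepsilon .\qedhere
\]
\end{proof}

\noindent{\em Proof of the lower bound in Theorem~\ref{thm:below}.}
Let $\pi$ be a prior on $\Theta$ with support $\Theta_0$ and with $\TV(\P_\pi,\P_0)<1/2$. Put $\chi_0=\chi(c_*\Theta_0)\ge\chi(c_*\Theta)$. We may assume that $\chi_0>0$. Let $\rho$ be a minimizing prior on $c_*\Theta_0$, and let $f(z)=\int e^{\ip{\theta'}z}d\rho(\theta')$. Then $f(0)=1$ and $\|f\|^2=e^{\chi_0}$. By Lemma~\ref{lem:basic}(2), $f\ge e^{\chi_0}$ on $c_*\Theta_0$.

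The function $h=(f-1)/\sqrt{e^{\chi_0}-1}$ thus has $h(0)=0$ and $\|h\|=1$, and $h\ge\sqrt{e^{\chi_0}-1}$ on $c_*\Theta_0$. Proposition~\ref{prop:small} gives $\TV(\P_\pi,\P_0)\ge\sqrt{e^{\chi_0}-1}$. The theorem follows from Lemma~\ref{lem:basic}(1). \qed

\section{Proofs for symmetric alternatives}\label{sec:sym}

\subsection{Proof of Theorem~\ref{thm:chernoff}}
Let $F=\log L_\pi$. By symmetry, the law of $F$ under $\P_\theta$ is the same for all $\theta\in\Theta$, and so it equals the law of $F$ under $\P_\pi$. The likelihood ratio test is therefore minimax, and $\cR(\Theta)=\E_0\min(1,L_\pi)\le e^{-\mathcal C}$.

Apply Lemma~\ref{lem:ehr} to $F(\theta+\cdot)$. Under $\P_\pi$, the variable $F$ has the law of $g(\xi)$ with $g$ convex and nondecreasing. Thus
\[
\cR(\Theta)\ge\P(g(\xi)\le0),\qquad\E_0L_\pi^{1-u}=\E e^{-ug(\xi)} .
\]
If $g(0)\le0$, then $\cR(\Theta)\ge1/2$ and we are done. Otherwise, the identity $\E e^{-g(\xi)}=1$ forces $g$ to take negative values. So $g(-z)=0$ for some $z>0$, and $\cR(\Theta)\ge\Phi(-z)$. A supporting line at $-z$ gives $g(\xi)\ge b(\xi+z)$ with $b>0$. Hence
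\[
\E_0L_\pi^{1-u}\le\exp(u^2b^2/2-ubz),\qquad0\le u\le1 .
\]
The choice $u=1$ shows that $b\ge2z$. We may therefore take $u=z/b$, which gives $\mathcal C\ge z^2/2$. The last assertion follows from the standard Gaussian tail bound. \qed

\subsection{Proof of Theorem~\ref{thm:template}}
For each $i$, choose $n_i$ disjoint blocks of $\Omega_i$, each of size $\lfloor N_i/n_i\rfloor\ge N_i/(2n_i)$. Assign one block to each vertex of $V_i$. In a \emph{block embedding}, the images $\sigma(v)$ are independent and uniform in their blocks. Two block embeddings $\sigma,\sigma'$ have the following properties:
\begin{itemize}
\item $\sigma(f)=\sigma'(f')$ for edges $f,f'$ if and only if $f=f'$ and $\sigma=\sigma'$ on $f$;
\item given $\sigma$, an independent $\sigma'$ agrees with it on $U$ with probability at most $2^ne^{-\ell(U)}$.
\end{itemize}

\medskip
\noindent{\em Proof of part 1.}
Use the block prior and sum over the set $U$ where the two embeddings agree. The second moment for $c\Theta/\sqrt2$ is then at most $4^ne^{\kappa(c)}$.

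For the lower bound, recall that the uniform prior is optimal. Two uniform embeddings agree on $U$ with probability at least $\prod_iN_i^{-|U\cap V_i|}\ge e^{-\ell(U)-n\log n}$. When they do, they share at least $e(U)$ edges. This proves the bound with $\Delta=n\log n$.

For the complete template, the expression in \eqref{eq:kappa} is affine in each $|U\cap V_i|$. It follows that
\begin{equation}\label{eq:complete}
\kappa(c)=\big(c^2w/2-\ell(V)\big)^+ .
\end{equation}
Two uniform subtensors coincide with probability $\prod_i\binom{N_i}{n_i}^{-1}\ge e^{-\ell(V)-n}$. Since also $\chi\ge0$, the bound holds with $\Delta=n$.

\medskip
\noindent{\em Proof of part 2.}
Choose $c\in[0,1]$ with $\kappa(c)=\min(x,\kappa(1))$. We will weaken the signal edge by edge until it lies between the two hypotheses.

\smallskip
\noindent{\bf The weakened signal.}
Let $G_u(U)=u^2A^2e(U)/2-\ell(U)$. The function $e$ is increasing and supermodular, and $\ell$ is additive. Suppose that $U$ maximizes $G_u$ and $U'$ maximizes $G_{u'}$, with $u\le u'$. Then
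\[
G_{u'}(U\cup U')-G_{u'}(U')\ge G_{u'}(U)-G_{u'}(U\cap U')\ge G_u(U)-G_u(U\cap U')\ge0 .
\]
So $G_u$ has a largest maximizer $U(u)$, and $U(u)$ increases with $u$. Choose $c=c_0<\dots<c_r=1$ such that $U(u)$ equals a fixed set $U_j$ on $(c_{j-1},c_j)$. By continuity, $U_j$ also maximizes $G_{c_j}$. Put $U_0=\emptyset$ and $U_{r+1}=V$. For $0\le j\le r$, give weight $\eta_f=c_jA$ to each edge $f$ that is contained in $U_{j+1}$ but not in $U_j$.

We claim that
\begin{equation}\label{eq:eta}
\frac12\sum_{f\subset U}\eta_f^2-\ell(U)\le x\quad\text{for all }U\subset V,
\qquad\frac12\sum_{f\in E}(A-\eta_f)^2=Y_\kappa(x).
\end{equation}
For the first assertion, let $U^j=U\cap(U_{j+1}\setminus U_j)$. At most $e(U_j\cup U^j)-e(U_j)$ edges inside $U$ belong to layer $j$. The left side is therefore at most $\sum_j[G_{c_j}(U_j\cup U^j)-G_{c_j}(U_j)]$. The terms with $j\ge1$ are nonpositive, and the term $j=0$ is at most $\kappa(c)\le x$.

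For the second assertion, note that $\kappa'(u)=uA^2e(U(u))$ for almost every $u$. Hence
\[
\frac12\sum_f(A-\eta_f)^2=\int_c^1(1-u)A^2e(U(u))\,du=\int_c^1\Big(\frac1u-1\Big)\kappa'(u)\,du=\int_c^1\frac{\kappa(u)-\kappa(c)}{u^2}\,du,
\]
and the last integral is $Y_\kappa(x)$.

\smallskip
\noindent{\bf Change of measure.}
Let $Q_\sigma$ be the Gaussian law with mean $\eta_f$ at $\sigma(f)$ and mean zero elsewhere. Let $Q$ be its average over block embeddings, and let $L=dQ/d\P_0$. Under $Q_\sigma$, write $X_{\sigma(f)}=\eta_f+Z_f$, and integrate out all the other coordinates. By the two properties of block embeddings and \eqref{eq:eta},
\[
\E_{Q_\sigma}[L\mid(Z_f)_f]\le2^n\sum_U\exp\Big(-\ell(U)+\sum_{f\subset U}\big(\tfrac12\eta_f^2+\eta_fZ_f\big)\Big)
\le4^n\exp\Big(x+\max_U\sum_{f\subset U}\eta_fZ_f\Big).
\]
The maximum is over $2^n$ centered Gaussian variables of variance at most $w$. It is at most $C\sqrt{nw}$ with probability at least $7/8$. By Markov's inequality, $Q(L\le e^{x+\epsilon})\ge3/4$ with $\epsilon=C(n+\sqrt{nw})$.

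Let $T$ be any test. If $\E_QT\ge1/2$, then
\[
\alpha(T)\ge e^{-x-\epsilon}\,\E_Q\big[T\mathbf 1_{\{L\le e^{x+\epsilon}\}}\big]\ge e^{-x-\epsilon}/4 .
\]
Otherwise $\E_{Q_\sigma}(1-T)\ge1/2$ for some $\sigma$. By \eqref{eq:eta}, the mean of $Q_\sigma$ is at distance $\sqrt{2Y_\kappa(x)}$ from $A\mathbf 1_{\sigma(E)}$. The Neyman--Pearson lemma for a Gaussian shift then gives $\beta(T)\ge\Phi(-\sqrt{2Y_\kappa(x)})$.

\medskip
\noindent{\em Proof of part 3.}
Since $\kappa(c)\le c^2w/2$, the function $Y_\kappa$ is continuous, nonincreasing and bounded by $w/2$. So $x_*$ exists, is unique and is at most $w/2$. The upper bound on $-\log\cR$ follows from part~2 with $x=x_*$.

For the lower bound we may assume that $x_*\ge\Delta$. By part~1, the profile $K(c)=\chi(c\Theta/\sqrt2)$ satisfies $Y_K(x_*-\Delta)\ge Y_\kappa(x_*)=x_*$. Theorem~\ref{thm:upper} then gives $\cR(\Theta)\le e^{-x_*+\Delta}$. \qed

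\subsection{Proof of Corollary~\ref{cor:tensor}}
\noindent{\em Part 1.}
By Lemma~\ref{lem:basic}(2), we may restrict to priors that are invariant under permutations of each index. For $\Theta^\pm$ we may also require invariance under sign changes of the entries. The supports of two independent signals then share $J$ entries. In the one-sided case, $\ip\theta{\theta'}\ge A^2J$. In the two-sided case, averaging over signs turns $e^{\ip\theta{\theta'}}$ into $\prod_j\cosh(\theta_j\theta_j')\ge(\cosh A^2)^J$. Equality holds when all nonzero entries have absolute value $A$.

\smallskip
\noindent{\em Part 2.}
The class $\Theta^+(A)$ contains the alternative given by the complete template, and by part~1 the two have the same profile $\chi$. So the proof of Theorem~\ref{thm:template}(3) applies to $\Theta^+(A)$. By \eqref{eq:complete}, $x_*=0$ if $w\le2\Lambda$. Otherwise $x_*=c^2w/2-\Lambda=(1-c)^2w/2$ for some $c\in(0,1)$. Solving gives $x_*=(w-2\Lambda)^2/(8w)$.

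\smallskip
\noindent{\em Parts 3 and 4.}
Comparison with sampling with replacement \citep{Hoe} gives $\E e^{tJ_i}\le\exp((e^t-1)n_i^2/N_i)$ for $t\ge0$. Let $v>0$ satisfy $vm/\min_in_i\to0$, and integrate out $J_1,\dots,J_d$ in turn in $\E e^{vJ}$. At each step the coefficient $t$ is at most $(1+o(1))vm/n_i$, so $e^t-1=(1+o(1))t$. Using Jensen's inequality for the reverse bound, we obtain
\begin{equation}\label{eq:linear}
\log\E e^{vJ}\sim v\,\E J=vm^2/D .
\end{equation}
Part~3 follows from \eqref{eq:linear} and Corollary~\ref{cor:risk}(3).

For part~4, put $r=A^2m$. Since $\cosh A^2\le e^{A^4/2}$, \eqref{eq:linear} gives $\chi(\Theta^\pm(A))\le(1+o(1))r^2/(2D)$. By \eqref{eq:risk},
\[
\log\cR(\Theta^{(p)}(A))\ge\log\cR(\Theta^\pm(A))\ge-(1+o(1))\frac{r^2}{16D}.
\]
Conversely, every $\theta\in\Theta^{(p)}(A)$ has $|\theta|^2\ge r$, by the power mean inequality. Consider the test that rejects when $|X|^2>D+r/2$, and put $t=r/(4D)$. The hypothesis forces $A\to0$, and hence $t\to0$. The chi-square moment generating function gives
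\[
\alpha\le\exp\Big(-\frac{tr}2+(1+o(1))Dt^2\Big),\qquad
\beta\le\exp\Big(\frac{tr}2+Dt^2-\frac{tr}{1+2t}\Big).
\]
Both bounds equal $\exp(-(1+o(1))r^2/(16D))$, which completes the proof. \qed

\end{document}
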